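\documentclass[oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Zh}{\hat{\mathbb{Z}}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\x}{\mathrm{x}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dif}{\,\mathrm{d}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Lip}{Lip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
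\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\title[Genus Orbits without Congruence Conditions]{Genus Orbits on Kuga--Sato Varieties without Congruence Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $\Gal(\bar\Q/\Q^{\mathrm{ab}})$-orbits of every strict sequence of special points equidistribute on the Kuga--Sato variety $W^r$, for every $r$. Khayutin's theorem gives this under congruence conditions at two fixed primes, which he expected to be unnecessary. Our error term is $M^{-c}+\exp(-c\log|D|/\log\log|D|)$, where $D$ is the discriminant and $M$ is the size of the shortest relation among the marked torsion points. The same bound holds for toral packets attached to real quadratic fields.

The proof replaces measure rigidity by a finite argument that uses many split primes at once. These primes come from the recently established zero-free half-plane for Dirichlet $L$-functions.
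\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We state the result first for Galois orbits, and then in the ad\`elic form in which it is proved.

\subsection{Equidistribution of Genus Orbits of Special Points}
Fix $r\geq1$ and a connected modular curve $Y$ of neat level, defined over $\Q$. The complex Kuga--Sato variety $W^r\to Y$ classifies elliptic curves $A$ with level structure and with $r$ marked points $X_1,\ldots,X_r\in A$. It has a natural probability measure $m$, hyperbolic on $Y$ and Haar on the fibers.

A point $x\in W^r$ is \emph{special} if $A$ has complex multiplication and all $X_j$ are torsion. Following Khayutin \cite{Kha}, we call $\mathcal O(x)=\Gal(\bar\Q/\Q^{\mathrm{ab}}).x$ its \emph{genus orbit}. Let $D$ be the discriminant of $\operatorname{End}(A)$, and put
\[
M=\min\Big\{\|b\|_\infty : 0\neq b\in\Z^r,\ \sum_j b_jX_j=0\Big\},
\qquad
\cL(D)=\exp\left(\frac{\log|D|}{\log\log|D|}\right).
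\]
A sequence of special points is \emph{strict} if $|D|\to\infty$ and $M\to\infty$ along it. This is equivalent to the definition in \cite{Kha}, and it is clearly necessary for equidistribution.

\begin{thm}\label{thm:genus}
There is $c=c(r)>0$ such that for every special point $x\in W^r$ and every compactly supported Lipschitz function $f$ on $W^r$
\[
\frac1{|\mathcal O(x)|}\sum_{y\in\mathcal O(x)}f(y)=\int_{W^r}f\dif m+O_f\big(M^{-c}+\cL(D)^{-c}\big).
\]
In particular, the genus orbits of any strict sequence equidistribute.
\end{thm}

\subsection{Equidistribution of Torus Orbits}
Let $\G=\mathbf{SL}_2$ and $\bP^r=\G\ltimes\bM_{2\times r}$, with $(g,x)(g',x')=(gg',x+gx')$. Write $[\bP^r]=\bP^r(\Q)\backslash\bP^r(\A)$, and similarly for other groups. The Haar probability measure on any of these spaces is denoted by $m$.

Let $E\subset\bM_2(\Q)$ be a quadratic field and $\T<\G$ its torus of norm one elements. For $(l,\x)\in\bP^r(\A)$, the \emph{homogeneous toral set} $\cH=[\T(\A)(l,\x)]$ carries the probability measure $\mu$ that comes from the Haar measure of $[\T]$.

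\begin{defi}
We call $\cH$ \emph{normalized} if $\x_\infty=0$ and $l_\infty^{-1}\T(\R)l_\infty$ is either $\mathbf{SO}_2(\R)$ or the diagonal subgroup. Its \emph{discriminant} $D$ is that of the order $E\cap l_f\bM_2(\Zh)l_f^{-1}$. Its \emph{torsion order} $N$ is the order of $l_f^{-1}\x_f$ modulo $\bM_{2\times r}(\Zh)$. Finally, $M$ is the least value of $\|b\|_\infty$ over $0\ne b\in\Z^r$ with $l_f^{-1}\x_fb\in\Zh^2$.
\end{defi}

Any homogeneous toral set can be normalized by a real translation. For $D<0$, the normalized ones are the $K_\infty$-invariant sets of \cite{Kha}. A function on $[\bP^r]$ has \emph{level} $R$ if it is right invariant under the principal congruence subgroup of level $R$ in $\bP^r(\Zh)$. We fix a left invariant Riemannian metric on $\bP^r(\R)$, and let $\|f\|_{\Lip}$ be the sum of $\|f\|_\infty$ and the Lipschitz constant of $f$ along $\bP^r(\R)$-orbits.

\begin{thm}\label{thm:main}
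There is $c=c(r)>0$ such that for every normalized homogeneous toral set in $[\bP^r]$ and every function $f$ of level $R$
\[
|\mu(f)-m(f)|\ll_r R\,\|f\|_{\Lip}\big(M^{-c}+\cL(D)^{-c}\big).
\]
\end{thm}

Nothing is assumed about the sign of $D$, the splitting of any prime, the conductor of the order, or the prime factors of $N$.

\subsection{Earlier Work}
Khayutin \cite[Theorem 1.5]{Kha} obtained equidistribution, without a rate, for strict sequences with $D<0$ in which two fixed primes split and divide the conductor and the torsion order to bounded powers. He suggested that these conditions could be dropped, and Theorem \ref{thm:main} confirms this. His argument combines the joinings theorem of Einsiedler and Lindenstrauss \cite{EL} with a cross-correlation estimate. Di, Wang and Yang \cite{DWY} found an error in a lemma used for that estimate. They repaired the proof and extended the theorem to totally real base fields, keeping the conditions at two primes. We use neither the joinings theorem nor cross-correlations.

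For products of two quaternionic quotients, Blomer, Brumley and Radziwi\l\l\ \cite{BBR} replaced two fixed split primes by an abundance of small ones, using mollifiers and spectral theory. Such an abundance is now known for every quadratic field, by OpenAI's zero-free half-plane \cite{Ope}. This has been applied to mixing of ring class packets in \cite{Mix}. We rely on that recent preprint, quoted as Theorem \ref{thm:qrh}, and it enters only through Lemma \ref{lem:primes}. The same input also follows from the Alp\"oge--Claude proof of the Riemann hypothesis for Dirichlet $L$-functions, see \cite{Ban}.

\subsection{Methods}
Fourier expansion along the fibers, as in \cite{SV}, reduces the problem to one family of Weyl sums on $[\bP^2]$. There are two main steps.

\subsubsection{Unipotent Invariance}
We show that for most split primes $p$ of a suitable size, $\mu$ is almost invariant under a $p$-adic unipotent subgroup. The torus action defines a cocycle with values in $\bP^2(\Q)$, which we reduce modulo $p^2$. By Duke's theorem its linear parts at different $p$ are nearly independent. Hence, for most $p$, they are nearly independent of any given observation of small entropy. We have no control of the translation part. However, Lemma \ref{lem:gap} gives a spectral gap that survives an arbitrary choice of translations.

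Extracting unipotent invariance from commuting diagonal elements is the principle behind \cite{EL}. Our independence lemma is a moment analogue of Tao's entropy decrement argument \cite{Tao}. Lemma \ref{lem:gap} is in the spirit of the work of Lindenstrauss and Varj\'u \cite{LV} on affine groups. The use of Cauchy--Schwarz against a commuting action follows Venkatesh \cite{Ven}.

\subsubsection{Unipotent Averages}
The unipotent average of a test function is an exponential sum over matrices of determinant $p$. The circle method shows that it is small away from torsion sections. Being close to a torsion section forces $p$ to divide one of a few non-zero integers that do not depend on $p$. As in Gallagher's larger sieve \cite{Gal}, this can only happen for few primes.

\subsection{Further Discussion}
A power of $M$ is the best possible dependence, apart from the exponent. Indeed, if $b$ is a shortest relation, then a fixed bump function of $\sum b_jX_j$ supported away from the zero section has Lipschitz norm $O(M)$ and vanishes on the orbit.

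We do not obtain a power saving in $|D|$. The quantity $\cL(D)$ reflects the maximal size of the divisor function, see \S\ref{sec:standing}. To see what a power saving would involve, let $D=-q$ with $q$ prime and mark a point in the kernel of $\sqrt{-q}$. The simplest Weyl sums are then essentially
$\sum_{n\le\sqrt q}\rho(n)\sum_{y^2\equiv hn\ (q)}e(y/q)$,
where $\rho(n)$ counts ideals of norm $n$. Their length is at the P\'olya--Vinogradov threshold. We also do not treat base fields other than $\Q$.

\subsection{Organization of the Paper}
In \S\ref{sec:prelim} we collect the inputs and state the bound for Weyl sums. In \S\ref{sec:large} we dispose of very large torsion orders. The two main steps occupy \S\ref{sec:invariance} and \S\ref{sec:averages}, and the theorems are deduced in \S\ref{sec:final}. Appendix \ref{app:duke} recalls how the required form of Duke's theorem follows from subconvexity.

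\section{Preliminaries}\label{sec:prelim}
\subsection{Notations}
The letter $c$ denotes a positive constant that may change between occurrences. Outside \S\ref{sec:final}, these constants and all exponents written $O(1)$ are absolute. We may assume that $|D|$ is large.

Averages over finite sets are written $\E$, and $\|\cdot\|$ is the operator norm. Put $e(x)=e^{2\pi ix}$, and let $\psi$ be the character of $\A/\Q$ with $\psi_\infty=e$. Set
\[
a_p=\diag(p,p^{-1})\in\G(\Q_p),\qquad u(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix}.
\]
In what follows $u(b)$ is always placed at the prime $p$.

Let $\cF\subset\G(\R)$ be a strict fundamental domain for $\G(\Z)$ lying over the usual one in the upper half-plane. By strong approximation, each $z\in[\bP^r]$ has a unique \emph{reduced representative}
\[
(z_\infty,k(z))\in\big(\cF\times[0,1)^{2r}\big)\times\bP^r(\Zh).
\]
Let $\bar k(z)\in\G(\Zh)$ be the linear part of $k(z)$, and let $\hgt(z)$ be the norm of the linear part of $z_\infty$. Both depend only on the image of $z$ in $[\G]$.

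\subsection{Equidistribution on the Base}
From now on $\mu$ is the measure of a normalized homogeneous toral set. We use Duke's theorem \cite{Duk} in the following form, see Appendix \ref{app:duke}.

\begin{thm}\label{thm:duke}
If $f$ is a function of level $n$ on $[\G]$, then $|\mu(f)-m(f)|\ll n^{O(1)}|D|^{-c}\|f\|_{\Lip}$.
\end{thm}

In particular, for all $H\geq1$,
\begin{equation}\label{eq:cusp}
\mu(\hgt>H)\ll H^{-2}+|D|^{-c}.
\end{equation}

\begin{lem}\label{lem:cells}
Let $z$ have law $\mu$, and measure distances between laws in $\ell^1$.
\begin{enumerate}
\item The law of $\bar k(z)\bmod n$ is within $O(n^{O(1)}|D|^{-c})$ of uniform.
\item Let $h\in\G(\A_f)$ with $n'h$ integral. Let $a=\prod_{q\mid d}a_q^{\pm1}$, where $d$ is square-free, prime to $n$, and has no prime factor below $200$. Then the law of $(\bar k(zh),\bar k(zha))\bmod n$ is within
\[
O\big(n^{O(1)}d^{-1/2}+(nn'd)^{O(1)}|D|^{-c}\big)
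\]
of the uniform law on $\G(\Z/n)^2$.
\end{enumerate}
\end{lem}
\begin{proof}
The indicator of $\{\bar k\equiv k_0\bmod n\}$ lies between two $[0,1]$-valued functions of level $n$ and Lipschitz norm $O(1/\delta)$ whose difference has Haar integral $O(\delta^{1/2})$. Translation by $h$ or $ha$ preserves Lipschitz norms and multiplies the level by at most $(n'd)^2$. Apply Theorem \ref{thm:duke} to these functions and their products, with $\delta$ a small power of $|D|^{-1}$. This replaces $\mu$ by $m$, at the cost of the terms containing $|D|^{-c}$.

Under $m$ the variable $\bar k$ is uniform. On mean zero functions in $L^2([\G])$ that are $\G(\Z_q)$-invariant for all $q\mid d$, the bound $7/64$ towards Ramanujan \cite{KS} shows that matrix coefficients of $a$ are at most $\prod_{q\mid d}4q^{-25/32}\le d^{-1/2}$ times the product of the norms. This gives the remaining term.
\end{proof}

\subsection{Split Primes}
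\begin{thm}[\cite{Ope}]\label{thm:qrh}
No Dirichlet $L$-function has a zero in the half-plane $\Re s>7/8$.
\end{thm}

\begin{lem}\label{lem:primes}
If $x\geq(\log|D|)^{20}$, then at least $x/(3\log x)$ primes $p\in(x,2x]$ satisfy $\left(\frac Dp\right)=1$.
\end{lem}
\begin{proof}
The explicit formula gives $\sum_{p\le x}\left(\frac Dp\right)\log p\ll x^{7/8}\log^2(|D|x)=o(x)$. Now use the prime number theorem.
\end{proof}

Any fixed exponent in place of $20$ would serve equally well.

\subsection{Weyl Sums}
Write $\bP=\bP^2=\G\ltimes\bM_2$.

\begin{defi}
A \emph{weight of complexity} $B\geq2$ is a function $\phi$ on $\G(\A)$, of some level $R\le B$, supported in $\{\|g_\infty\|\le B\}\times\G(\Zh)$, whose left invariant real derivatives of each order $j\geq0$ are $O_j(B^j)$. It defines a function on $[\bP]$ by
\[
F_\phi(g,x)=\sum_{\gamma\in\G(\Q)}\phi(\gamma g)\,\psi(\tr\gamma x).
\]
\end{defi}

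At each point the sum has $B^{O(1)}$ non-zero terms. The function $F_\phi$ has level $R$, and $\|F_\phi\|_{\Lip}\ll B^{O(1)}$.

\begin{thm}\label{thm:weyl}
For a normalized homogeneous toral set in $[\bP]$ with discriminant $D$ and torsion order $N$,
\[
\mu(F_\phi)\ll B^{O(1)}\big(N^{-c}+\cL(D)^{-c}\big).
\]
\end{thm}

The two columns of $\x$ are allowed to satisfy relations. This is what will let us treat all $r$ at once. In \S\S\ref{sec:large}--\ref{sec:averages} we fix $\cH\subset[\bP]$ and $F=F_\phi$.

Let $\sqrt D\in E$ be a square root of $D$; it lies in the order of $\cH$. Suppose that $t\in\T(\A)$, $\gamma\in\G(\Q)$, and that $g=\gamma tl$ has $g_f\in\G(\Zh)$. Put $J=\gamma\sqrt D\gamma^{-1}$. Since $g^{-1}Jg=l^{-1}\sqrt D\,l$ and $\cH$ is normalized,
\begin{equation}\label{eq:J}
J\in\bM_2(\Z),\qquad \tr J=0,\qquad J^2=D,\qquad \|J\|\le\|g_\infty\|^2|D|^{1/2}.
\end{equation}
As $D$ is not a square, $J$ has no rational eigenvector.

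\section{Large Torsion Order}\label{sec:large}
When $N$ is very large, a compact subgroup of the torus already provides enough cancellation.

\begin{prop}\label{prop:large}
There is an absolute constant $C_1$ such that $\mu(F)\ll B^{O(1)}|D|^{-c}$ whenever $N>|D|^{C_1}$.
\end{prop}

Define $U=\prod_pU_p<\T(\A_f)$ as follows. For $p\nmid2DR$ let $U_p$ be the group of norm one elements of $\Z_p[\sqrt D]$. For $p\mid2DR$ let $U_p=\exp(p^s\Z_p\sqrt D)$, where $s=2+\operatorname{ord}_pR$. Write elements of $U$ as $v_1+v_2\sqrt D$, and let $\dif v$ be the Haar probability measure.

\begin{lem}\label{lem:conic}
If $(\alpha,\beta)\in\A_f^2$ has order $n$ modulo $\Zh^2$, then
$\int_U\psi(v_1\alpha+v_2\beta)\dif v\ll(R|D|)^{O(1)}n^{-1/3}$.
\end{lem}
\begin{proof}
The integral factors over the primes. Let $p^\nu\,\|\,n$ with $\nu\geq1$.

Suppose $p\nmid2DR$. The local factor is an average over the solutions of $v_1^2-Dv_2^2\equiv1\bmod p^\nu$, of which there are at least $\frac23p^\nu$. Detect the congruence by additive characters. The imprimitive characters contribute $0$, because $p^\nu(\alpha,\beta)$ is primitive. For the others we evaluate two quadratic Gauss sums. Up to sign, what remains is a Kloosterman sum $S(1,*;p^\nu)$. So the local factor is at most $3p^{-\nu/2}$.

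Suppose $p\mid2DR$. Put $C(y)=\cosh(y\sqrt D)$ and $S(y)=\sinh(y\sqrt D)/\sqrt D$. The phase is $\varphi(y)=\alpha C(y)+\beta S(y)$ with $y\in p^s\Z_p$. We have $\max(|\varphi|_p,|\varphi'|_p)=p^\nu$ everywhere, $|S(y)|_p=|y|_p$, and
\[
\varphi(y+y')=\varphi(y)C(y')+\varphi'(y)S(y'),\qquad
\varphi'(y+y')=D\varphi(y)S(y')+\varphi'(y)C(y').
\]
Let $h=s+\lceil\nu/2\rceil$. Modulo $\Z_p$ the phase is linear on cosets of $p^h\Z_p$. So the local factor is at most the proportion of $y$ with $|\varphi'(y)|_p\le p^h$. If $h<\nu$, the second identity shows that any two such $y$ are within $p^{h-\nu}/|D|_p$ of each other. In all cases the local factor is at most $p^{s+h-\nu}/|D|_p\le p^{2s+1-\nu/2}/|D|_p$.

Multiplying the local bounds proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:large}]
We may assume $B\le|D|$. The weight $\phi$ is right invariant under $l_f^{-1}Ul_f$. Hence
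\[
\mu(F)=\int_{[\T]}\sum_\gamma\phi(\gamma tl)\int_U\psi\big(v_1\tr\xi+v_2\tr J\xi\big)\dif v\dif t,
\]
where $\xi=\gamma t_f\x_f$ and $J=\gamma\sqrt D\gamma^{-1}$. Call $(t,\gamma)$ \emph{exceptional} if $\phi(\gamma tl)\ne0$ and the order $n$ of $(\tr\xi,\tr J\xi)$ is at most $|D|^{C}$. For a large absolute $C$, Lemma \ref{lem:conic} shows that the other pairs contribute $O(B^{O(1)}/|D|)$.

Put $\mathrm y=l_f^{-1}\x_f$ and $J_0=l_f^{-1}\sqrt D\,l_f$. With $g_f=\gamma t_fl_f\in\G(\Zh)$, the Cayley--Hamilton identity gives
\[
g_f(J_0\mathrm y+\mathrm yJ)=J\xi+\xi J=(\tr\xi)J+(\tr J\xi)I .
\]
So $n(J_0\mathrm y+\mathrm yJ)$ is integral. For two exceptional pairs it follows that $nn'\mathrm y(J-J')$ is integral, and hence that $N\mid nn'\det(J-J')$. By \eqref{eq:J}, this forces $\det(J-J')=0$ once $C_1$ is large enough.

Thus $J-J'$ is nilpotent. It anticommutes with $J$, because $J^2=J'^2$. If it were non-zero, its kernel would be a rational eigenline of $J$. Therefore all exceptional pairs have the same $J$.

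The corresponding elements $\gamma t_\infty l_\infty$ then lie in one left coset of $l_\infty^{-1}\T(\R)l_\infty$ and have norm at most $B$. So their images in $\G(\Z)\backslash\G(\R)$ lie on a curve of length $O(B)$. Theorem \ref{thm:duke}, applied to a bump function around this curve, shows that the exceptional $t$ have measure $O(B^{O(1)}|D|^{-c})$.
\end{proof}

\section{Invariance under a Unipotent Subgroup}\label{sec:invariance}
\subsection{Standing Assumptions}\label{sec:standing}
In this section and the next we assume $N\le|D|^{C_1}$. We need three absolute constants: a small $\kappa_0$, a large $C_0$, and then $\kappa$, small in terms of $C_0$. The exponents $O(1)$ in this section do not depend on them. Put
\[
\Delta=|D|^\kappa,\qquad x_0=(\log|D|)^{20},\qquad
\omega=\left\lfloor\frac{\log\Delta}{\log2x_0}\right\rfloor,\qquad
P=2^{\kappa_0\omega},\qquad Q=\Delta^{C_0}.
\]
Then $\cL(D)^c\le P\le\Delta\le Q$. We may assume $B\le P$, since otherwise Theorem \ref{thm:weyl} is trivial.

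Call a prime $p\le2Q$ \emph{good} if $\left(\frac Dp\right)=1$ and $p\nmid2NR$. The second condition removes only $O(\log|D|)$ primes. Let $\cP$ and $\cQ$ be the sets of good primes in $(P,2P]$ and $(Q,2Q]$. By Lemma \ref{lem:primes}, $|\cP|\gg P/\log P$ and $|\cQ|\gg Q/\log Q$. The same lemma lets us choose a product $d_0\le\Delta$ of $\omega$ distinct good primes in $(x_0,2x_0]$. Set
\[
\cT=\Big\{\prod_{q\mid d}a_q : d\mid d_0\Big\}.
\]

If $p$ is good, then $l_p^{-1}\x_p$ is integral, and $l_p^{-1}\sqrt D\,l_p$ is integral with distinct eigenvalues modulo $p$. Translating $\cH$ on the right by an element of $\bP(\Z_p)$ does not change $D$, $N$ or $\mu(F)$. So we may assume that for all good $p$
\begin{equation}\label{eq:good}
\x_p=0\quad\text{and}\quad l_p^{-1}\sqrt D\,l_p\ \text{is diagonal}.
\end{equation}
Then $\mu$ is invariant under $a_p$ for every good $p$. For $p\in\cP$ define
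\[
F^{(p)}(z)=\E_{0\le j<p}\,F\big(zu(j/p)\big).
\]

\begin{prop}\label{prop:invariance}
We have $\E_{p\in\cP}|\mu(F)-\mu(F^{(p)})|^2\ll B^{O(1)}P^{-1/5}$.
\end{prop}

The proof needs three lemmata.

\subsection{A Spectral Gap with Arbitrary Translations}
Let $K_p=\G(\Z/p^2)\ltimes\bM_2(\F_p)$, a quotient of $\bP(\Z_p)$. Let $V^+$ and $V^-$ be the subgroups of $\bM_2(\F_p)$ on which the second row, respectively the first row, vanishes. In $K_p$ the elements $u(pj)$, $j\in\F_p$, commute with $\bM_2(\F_p)$. Norms of functions on finite groups are taken with respect to the uniform probability measure.

\begin{lem}\label{lem:gap}
Let $p$ be odd, and let $\sigma,\sigma'$ be right $V^-$-invariant functions on $K_p$. Assume that $\E_j\,\sigma(ku(pj))=0$ for all $k$. Then
\[
\E_{g\in\G(\Z/p^2)}\ \max_{s\in\bM_2(\F_p)}\Big|\E_{k\in K_p}\,\sigma(k)\overline{\sigma'\big((g,s)k\big)}\Big|\le2p^{-1/4}\|\sigma\|_2\|\sigma'\|_2 .
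\]
\end{lem}
\begin{proof}
For $\lambda\in\F_p^\times$ let $t_\lambda=\diag(\lambda,\lambda^{-1})$, using the multiplicative lift of $\lambda$ to $\Z/p^2$. Let $H_0=\{t_\lambda u(pj)\}$ and $H=H_0\ltimes\bM_2(\F_p)$. Both $V^-$ and $\{u(pj)\}$ are normal in $H$. The quotient $H/V^-$ is $\F_p^\times\ltimes(\F_p\times\F_p^2)$, where $\lambda$ acts by $(\lambda^2,\lambda)$.

Write $k=g_1h$ with $g_1\in\G(\Z/p^2)$ and $h\in H$ uniform, and move the maximum inside the average over $g_1$. The element $gg_1$ is uniform and independent of $g_1$. So we may write it as $g_2h_0$, with $g_2\in\G(\Z/p^2)$ and $h_0\in H_0$ uniform. Put $v=\sigma(g_1\,\cdot)$ and $v'=\sigma'(g_2\,\cdot)$, and let $\rho$ be the left regular representation of $H/V^-$. The left side of the lemma is at most the average over $g_1,g_2$ of
\begin{equation}\label{eq:coefficient}
\E_{\lambda,j}\max_{s\in V^+}\big|\langle\rho(t_\lambda)\rho(u(pj)s)v,v'\rangle\big| .
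\end{equation}
It suffices to bound \eqref{eq:coefficient} by $2p^{-1/4}\|v\|_2\|v'\|_2$.

Decompose $v$ and $v'$ according to the characters $e((\alpha j+\beta\cdot s)/p)$ of $\F_p\times\F_p^2$. By hypothesis only $\alpha\ne0$ occurs in $v$. The operators $\rho(t_\lambda)$ permute the eigenspaces, with orbits $\{(x^2\alpha,x\beta):x\in\F_p^\times\}$. By Cauchy--Schwarz we may assume that $v$ and $v'$ belong to a single orbit.

If $\beta\ne0$, the matrix coefficient in \eqref{eq:coefficient} has the form
\[
\sum_{x\in\F_p^\times}b_\lambda(x)\,e\left(\frac{j\alpha x^2+(\beta\cdot s)x}{p}\right),
\qquad |b_\lambda(x)|\le\|v_x\|_2\|v'_{x/\lambda}\|_2,
\]
where $v_x,v'_x$ are the components. The sums $x_1+x_2$ and $x_1^2+x_2^2$ determine $\{x_1,x_2\}$. Therefore
\[
\E_j\sum_{y\in\F_p}\Big|\sum_xb_\lambda(x)e\left(\frac{j\alpha x^2+yx}p\right)\Big|^4\le2p\Big(\sum_x|b_\lambda(x)|^2\Big)^2 .
\]
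Moreover, $\E_\lambda\sum_x|b_\lambda(x)|^2\le\|v\|_2^2\|v'\|_2^2/(p-1)$. So \eqref{eq:coefficient} is at most $(2p)^{1/4}(p-1)^{-1/2}\|v\|_2\|v'\|_2$.

If $\beta=0$, the coefficient does not depend on $s$, and the orbit has $(p-1)/2$ elements. The mean square of the coefficient over $(\lambda,j)$ is then at most $2\|v\|_2^2\|v'\|_2^2/(p-1)$. Both bounds suffice.
\end{proof}

\subsection{Decoupling}
In the next lemma nothing is assumed about the joint law of $Z$ and the $Y_p$.

\begin{lem}\label{lem:decouple}
Let $\ell\geq1$ and $n=|\cP|$. Let $Z$ be a random variable with at most $n^{\ell/2}$ values. Let $Y_p$, $p\in\cP$, be random elements of finite sets, such that the joint law of any $2\ell$ or fewer of them is within $n^{-\ell}$ of uniform. Then for all functions with $|f_p|\le1$, the expectation of
\[
\Big|\E_{p\in\cP}\big(f_p(Z,Y_p)-\E_yf_p(Z,y)\big)\Big|
\]
is at most $4\ell n^{-1/4}$.
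\end{lem}
\begin{proof}
Replace $Z$ by a fixed value $\zeta$ and expand the $2\ell$-th moment. A tuple of primes in which some prime occurs exactly once has expectation at most $4^\ell n^{-\ell}$ in absolute value. There are at most $\ell^{2\ell}n^\ell$ other tuples. So the moment is at most $2\cdot4^\ell\ell^{2\ell}n^{-\ell}$. The moment for the random $Z$ is at most the sum of these moments over all $\zeta$. Now apply H\"older's inequality.
\end{proof}

We use the lemma when $Z$ has at most $X$ values, $P\le X\le|D|$, with $\ell=\lceil2\log X/\log|\cP|\rceil$. Then $(2P)^{4\ell}\le X^{O(1)}$ and $\ell\ll\log|D|$. Thus the hypothesis only concerns moduli of size $X^{O(1)}$ and a precision $X^{-O(1)}$, and the resulting error is $O(P^{-1/5})$.

\subsection{Flattening}
For $p\in\cP$ put
\[
\Phi_p(z)=F(za_p),\qquad
\Psi_p(z)=\E_{t\in\cT}\Big(\Phi_p(zt)-\E_j\,\Phi_p\big(ztu(pj)\big)\Big).
\]
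Since $u(pj)a_p=a_pu(j/p)$, the invariance of $\mu$ gives
\begin{equation}\label{eq:Psi}
\mu(\Psi_p)=\mu(F)-\mu(F^{(p)}).
\end{equation}
The function $\Phi_p$ is invariant under $a_p\bP(\Z_p)a_p^{-1}$. Hence, for $k\in\bP(\Z_p)$, the values $\Phi_p(zk)$ and $\Psi_p(zk)$ depend only on the image of $k$ in $K_p/V^-$. The function $\Psi_p$ has level $Rd_0^2p^2$, and $\|\Psi_p\|_{\Lip}\ll B^{O(1)}$.

The trivial bound for the sum in the next lemma is $p^2B^{O(1)}$. Saving this factor $p^2$ is the purpose of the average over $\cT$.

\begin{lem}\label{lem:flat}
Outside a set of $z$ of $\mu$-measure $O(1/P)$, we have for all $p\in\cP$ and $k\in K_p$
\[
\sum_{w\in V^+}|\Psi_p(zkw)|^2\ll B^{O(1)}.
\]
\end{lem}
\begin{proof}
As $w$ commutes with $u(pj)$, it is enough to prove this with $\E_t\Phi_p(zkwt)$ in place of $\Psi_p(zkw)$. Lift $k$ and $w$ to $\bP(\Z_p)$, keeping the second row of $w$ zero, and put $z_t=zka_pt$. Let $(g,x)$ be the reduced representative of $z_t$. Since $wa_p=a_p(p^{-1}w)$,
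\[
\Phi_p(zkwt)=\sum_\gamma\phi(\gamma g)\,\psi(\tr\gamma x)\,\psi_p\big(p^{-1}\tr(\gamma\bar k_p(z_t)w)\big).
\]
Only $\gamma\in\G(\Z)$ with $\|\gamma\|\le B^{O(1)}$ contribute. As a function of $w\in V^+\simeq\F_p^2$, the last factor is the character indexed by $\gamma c_t$, where $c_t\in\F_p^2\setminus\{0\}$ is the first column of $\bar k(z_t)\bmod p$. Parseval's identity for each $\gamma$ gives
\[
\sum_{w\in V^+}|\E_t\Phi_p(zkwt)|^2\ll B^{O(1)}p^2\,\E_{t,t'}\mathbf 1_{c_t=c_{t'}}.
\]

The function $\E_{t,t'}\mathbf 1_{c_t=c_{t'}}-(p^2-1)^{-1}$ of $z$ is non-negative. Apply Lemma \ref{lem:cells}(2) with $n=p$ and $a=t^{-1}t'$. The $\mu$-integral of this function is
\[
\ll P^{O(1)}\prod_{q\mid d_0}\frac{1+q^{-1/2}}2+\Delta^{O(1)}|D|^{-c}\ll P^{O(1)}(2/3)^\omega .
\]
By Markov's inequality, the function exceeds $p^{-2}$ on a set of measure $O(P^{O(1)}(2/3)^\omega)$. There are $P^{O(1)}$ pairs $(p,k)$, so the lemma follows if $\kappa_0$ is small enough.
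\end{proof}

\subsection{Proof of Proposition \ref{prop:invariance}}
\subsubsection{Discretization}
Split the part of $\cF\times[0,1)^4$ of height at most $\Delta$ into $\Delta^{O(1)}$ Borel pieces of diameter at most $1/\Delta$. Call the remainder the \emph{cuspidal} piece. Let $Z(z)$ record the piece containing $z_\infty$, together with $k(z)\bmod Rd_0^2$. It takes $\Delta^{O(1)}$ values, and it is invariant under $\bP(\Z_p)$ for all $p\in\cP$.

Suppose that a value $\zeta$ is not cuspidal and is attained at a point $z_\zeta$ outside the exceptional set of Lemma \ref{lem:flat}. Fix such a point and define
\[
\sigma_{p,\zeta}(k)=\Psi_p\big(z_\zeta k_p(z_\zeta)^{-1}k\big),\qquad k\in K_p.
\]
For all other $\zeta$ put $\sigma_{p,\zeta}=0$. These functions satisfy the hypotheses of Lemma \ref{lem:gap}, and
\begin{equation}\label{eq:sigma}
\max_k\sum_{w\in V^+}|\sigma_{p,\zeta}(kw)|^2\ll B^{O(1)},\qquad p^2\|\sigma_{p,\zeta}\|_2^2\ll B^{O(1)}.
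\end{equation}
Put $\Theta_p(z)=\sigma_{p,Z(z)}(k_p(z))$. If $z$ is neither cuspidal nor exceptional, then $|\Theta_p(z)-\Psi_p(z)|\ll B^{O(1)}/\Delta$. By \eqref{eq:cusp} and Lemma \ref{lem:flat},
\begin{equation}\label{eq:Theta}
\mu(\Theta_p)=\mu(\Psi_p)+O(B^{O(1)}/P).
\end{equation}

\subsubsection{Cauchy--Schwarz}
We average over the $a_q$ with $q\in\cQ$, apply Cauchy--Schwarz, and add the translates by $V^+$ using positivity:
\[
|\mu(\Theta_p)|^2\le\int\sum_{w\in V^+}\big|\E_{q\in\cQ}\Theta_p(za_qw)\big|^2\dif\mu(z)=\E_{q,q'\in\cQ}\,I_p(a_q^{-1}a_{q'}),
\]
where
\[
I_p(a)=\int\sum_{w\in V^+}\Theta_p(zw)\overline{\Theta_p(zaw)}\dif\mu(z).
\]
By \eqref{eq:sigma} the terms $q=q'$ contribute $O(B^{O(1)}/|\cQ|)$. In view of \eqref{eq:Psi} and \eqref{eq:Theta}, it remains to prove, for each fixed $a=a_q^{-1}a_{q'}$ with $q\ne q'$, that
\begin{equation}\label{eq:goal}
\E_{p\in\cP}I_p(a)\ll B^{O(1)}P^{-1/5}.
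\end{equation}

Let $\gamma(z)\in\bP(\Q)$ be the element for which $\gamma(z)\cdot(z_\infty,k(z)a)$ is the reduced representative of $za$. Then $k_p(za)=\gamma(z)k_p(z)$ for every $p\in\cP$. The denominators of $\gamma(z)$ divide $qq'$. If neither $z$ nor $za$ is cuspidal, its entries have size at most $\Delta^{O(1)}$, so it has $Q^{O(1)}$ possible values. Otherwise the integrand of $I_p(a)$ vanishes, and we record $\gamma(z)$ as the identity.

\subsubsection{First Decoupling}
For $g\in\G(\Z/p^2)$ put
\[
f_p\big((\zeta,\zeta',\gamma),g\big)=\sum_{w\in V^+}\sigma_{p,\zeta}(gw)\overline{\sigma_{p,\zeta'}(\gamma gw)}.
\]
This is $O(B^{O(1)})$ by \eqref{eq:sigma}. The sum over $V^+$ and the invariance under $V^-$ absorb the translation part of $k_p(z)$. So the integrand of $I_p(a)$ equals $f_p\big((Z(z),Z(za),\gamma(z)),\bar k_p(z)\big)$.

Apply Lemma \ref{lem:decouple} to the triple $(Z(z),Z(za),\gamma(z))$, with $X=Q^{O(1)}$ and $Y_p=\bar k(z)\bmod p^2$. Its hypothesis holds by Lemma \ref{lem:cells}(1), since $\kappa$ is small in terms of $C_0$. So, with an error $O(B^{O(1)}P^{-1/5})$ in \eqref{eq:goal}, we may replace $f_p$ by its average over $g$, which is
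\[
p^2\,\E_{k\in K_p}\,\sigma_{p,\zeta}(k)\overline{\sigma_{p,\zeta'}(\gamma k)}.
\]

\subsubsection{Second Decoupling}
Let $\bar\gamma$ be the linear part of $\gamma$ modulo $p^2$. The last expression is bounded in absolute value by
\[
f'_p\big((\zeta,\zeta'),\bar\gamma\big)=p^2\max_{s\in\bM_2(\F_p)}\Big|\E_{k\in K_p}\,\sigma_{p,\zeta}(k)\overline{\sigma_{p,\zeta'}\big((\bar\gamma,s)k\big)}\Big|,
\]
which is $O(B^{O(1)})$ by \eqref{eq:sigma}. Apply Lemma \ref{lem:decouple} to the pair $(Z(z),Z(za))$, with $X=\Delta^{O(1)}$ and
\[
Y_p=\bar k(za)\bar k(z)^{-1}\bmod p^2.
\]
Note that $Y_p=\bar\gamma(z)$ whenever $f_p'\neq0$. By Lemma \ref{lem:cells}(2) with $d=qq'$, the relevant joint laws are within $O(\Delta^{O(1)}Q^{-1}+Q^{O(1)}|D|^{-c})$ of uniform. This is small enough when $C_0$ is large and $\kappa$ is small.

So, with the same error as before, we may replace $f'_p$ by its average over $\bar\gamma$. By Lemma \ref{lem:gap} and \eqref{eq:sigma}, this average is $O(B^{O(1)}p^{-1/4})$. This proves \eqref{eq:goal} and the proposition. \qed

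\section{Unipotent Averages}\label{sec:averages}
We keep the assumptions of \S\ref{sec:standing}.

\begin{prop}\label{prop:averages}
We have $\E_{p\in\cP}\,\mu(|F^{(p)}|)\ll B^{O(1)}(N^{-c}+P^{-c})$.
\end{prop}

\subsection{Matrices of Prime Determinant}
For $\Xi\in\bM_2(\R)$, let $\langle\Xi\rangle$ be its distance to $\bM_2(\Z)$.

\begin{lem}\label{lem:circle}
Let $w$ be a smooth function on $\bM_2(\R)$, supported in $\|X\|\le B$, with derivatives of order $j$ bounded by $O_j(B^j)$. Let $p$ be prime and $H\geq1$. Suppose that $\langle n\Xi\rangle>H^2p^{-1/2}$ for all integers $1\le n\le H$. Then
\[
\frac1p\sum_{\substack{A\in\bM_2(\Z)\\ \det A=p}}w\big(A/\sqrt p\big)\,e(\tr A\Xi)\ll B^{O(1)}\big(H^{-1/3}+p^{-1/5}\big).
\]
\end{lem}
\begin{proof}
Put $L=\sqrt p$ and $\theta=1/100$. We use the $\delta$-method of Duke, Friedlander and Iwaniec \cite{DFI}, in the form given by Marmon and Vishe \cite[Proposition 1.2]{MV}. There are functions $\varpi_q\ll1$ such that for all integers $n$ and all $C>0$
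\[
\mathbf 1_{n=0}=\sum_{q\le L}\ \sideset{}{^*}\sum_{b\bmod q}\int_{|z|<(qL)^{-1+\theta}}\varpi_q(z)\,e\big((b/q+z)n\big)\dif z+O_C(L^{-C}).
\]
Insert this with $n=\det A-p$ and apply Poisson summation to $A$ modulo $q$. For a dual variable $A'\in\bM_2(\Z)$ the complete sum is
\[
\sum_{A\bmod q}e\left(\frac{b\det A+\tr AA'}q\right)=q^2e\left(-\frac{\bar b\det A'}q\right).
\]
The sum over $b$ is then the Kloosterman sum $S(p,\det A';q)$. As $q<p$, Weil's bound shows that it is at most $\tau(q)q^{1/2}$. Up to a negligible error, the quantity in the lemma is therefore
\begin{equation}\label{eq:poisson}
\ll\sum_{q\le L}\frac{\tau(q)}{q^{3/2}}\sum_{A'}\int_{|y|\le L^{1+2\theta}/q}\Big|I\Big(y,\frac Lq(q\Xi-A')\Big)\Big|\dif y,
\end{equation}
where $I(y,\Theta)=\int w(X)e(y\det X+\tr X\Theta)\dif X$.

The Fourier transform of $e(y\det X)$ has modulus $|y|^{-2}$. Hence $I\ll B^{O(1)}(1+|y|)^{-2}$. If $\|\Theta\|\geq10B(1+|y|)$, integration by parts gives $I\ll_CB^{O_C(1)}\|\Theta\|^{-C}$ for every $C$. Together these imply
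\[
\int_\R|I(y,\Theta)|\dif y\ll B^{O(1)}(1+\|\Theta\|)^{-1}.
\]
The second bound also shows that the terms of \eqref{eq:poisson} with $\|q\Xi-A'\|\geq20BL^{2\theta}$ contribute $O(B^{O(1)}/L)$.

For each $q$ there remain $O(B^4L^{8\theta})$ matrices $A'$. All but the one nearest to $q\Xi$ have $\|\Theta\|\geq L/(2q)$, so together they contribute
\[
\ll B^{O(1)}L^{8\theta-1}\sum_{q\le L}\tau(q)q^{-1/2}\ll B^{O(1)}p^{-1/5}.
\]
The nearest ones contribute
\[
\ll B^{O(1)}\sum_{q\le L}\frac{\tau(q)}{q^{3/2}}\Big(1+\frac{L\langle q\Xi\rangle}q\Big)^{-1}.
\]
In this sum the terms $q\le H$ give $O(H^{-1})$ by hypothesis, and the terms $q>H$ give $O(H^{-1/3})$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:averages}}
Let $\kappa_1>0$ be a small absolute constant. Put $H=\min(N^{1/2},P^{\kappa_1})$ and $H_0=H^{\kappa_1}$. We may assume $B<H$.

\subsubsection{The Exponential Sum}
Represent $z\in\cH$ as $(g,x)=(\gamma_0tl,\gamma_0t\x)$, with $t\in\T(\A)$, $\gamma_0\in\G(\Q)$ and $g\in\cF\times\G(\Zh)$. Then $x_\infty=0$, and $x_f$ has order $N$ modulo $\bM_2(\Zh)$. Let $J=\gamma_0\sqrt D\gamma_0^{-1}$. By \eqref{eq:good}, for every $p\in\cP$ we have $x_p=0$, and $g_p^{-1}Jg_p$ is diagonal.

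Given $p\in\cP$, choose an integer matrix $\delta$ of determinant $p$ such that
\[
k'=\diag(p,1)\,g_p^{-1}\delta^{-1}\in\G(\Z_p)\qquad\text{and}\qquad g_0=p^{-1/2}\delta g_\infty\in\cF.
\]
The first condition prescribes the index $p$ sublattice spanned by the rows of $\delta$, and the second selects a reduced basis of it. The map $g\mapsto\G(\Z)g_0$ has level $p$, commutes with right translation by $\G(\R)$, and sends $m$ to the Haar measure. So Theorem \ref{thm:duke} gives
\begin{equation}\label{eq:heights}
\mu\big(\max(\|g_\infty\|,\|g_0\|)>H_0\big)\ll H_0^{-2}+P^{O(1)}|D|^{-c}.
\end{equation}
Assume from now on that both norms are at most $H_0$.

In the sum
\[
F^{(p)}(z)=\frac1p\sum_{0\le j<p}\sum_{\gamma\in\G(\Q)}\phi\big(\gamma gu(j/p)\big)\psi(\tr\gamma x)
\]
substitute $A=p\gamma\delta^{-1}$. The support condition at the finite places says that $A$ is an integer matrix of determinant $p$ lying in $\G(\Z_p)\left(\begin{smallmatrix}1&-j\\0&p\end{smallmatrix}\right)k'$. As $j$ varies, this covers $p$ of the $p+1$ left $\G(\Z)$-cosets of such matrices, once each. Adding the missing coset changes the sum by $O(B^{O(1)}/p)$.

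We have $\gamma g_\infty=Ag_0/\sqrt p$, and the finite component of the weight depends only on $A\bmod R$. Moreover,
\[
\psi(\tr\gamma x)=e(\tr A\Xi),\qquad\text{where }\ \Xi\in\bM_2(\Q),\quad\Xi\equiv-p^{-1}\delta x_f\bmod\bM_2(\Zh).
\]
The matrix $\Xi$ is $p$-integral, because $x_p=0$.

Detect the class of $A\bmod R$ by additive characters, and extend the real weight smoothly from $\G(\R)$ to $\bM_2(\R)$. This produces $R^{O(1)}$ sums as in Lemma \ref{lem:circle}, with $(BH_0)^{O(1)}$ in place of $B$ and with frequencies in $\Xi+R^{-1}\bM_2(\Z)$. If $\kappa_1$ is small, we conclude that
\begin{equation}\label{eq:pointwise}
F^{(p)}(z)\ll B^{O(1)}H^{-1/4},
\end{equation}
unless
\begin{equation}\label{eq:bad}
\text{there are }1\le n<H^2\text{ and }Y\in n\Xi+\bM_2(\Z)\text{ with }\|Y\|\le H^3p^{-1/2}.
\end{equation}

\subsubsection{Avoiding the Torsion Sections}
Fix $z$, and suppose that \eqref{eq:bad} holds for $p$. Put $y=p\delta^{-1}Y$. The matrix $p\delta^{-1}=\sqrt p\,g_\infty g_0^{-1}$ is integral, so
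\[
y\in\bM_2(\Q),\qquad y\equiv-nx_f\bmod\bM_2(\Zh),\qquad\|y\|\le H^5.
\]
These conditions do not involve $p$, and they leave $H^{O(1)}$ possibilities for $(n,y)$. Since $n<N$, we have $y\ne0$. Let $v\in\Z^2$ be a non-zero column of $Ny$.

The matrix $Y$ is $p$-integral and $p\delta^{-1}=g_p\diag(1,p)k'$. Hence $v$ lies in $g_p(\Z_p\oplus p\Z_p)$. This lattice has index $p$ in $\Z_p^2$, and it is stable under $J$ because $g_p^{-1}Jg_p$ is diagonal. Therefore
\[
p\mid\det(v,Jv).
\]
This integer is non-zero, since $J$ has no rational eigenvector. By \eqref{eq:J} and $N\le|D|^{C_1}$, it has size at most $|D|^{O(1)}$. So for a given $z$, condition \eqref{eq:bad} holds for at most $H^{O(1)}\log|D|$ primes. For small $\kappa_1$ this is a proportion $O(P^{-1/2})$ of $\cP$.

Use the trivial bound $F^{(p)}\ll B^{O(1)}$ for these primes and on the set in \eqref{eq:heights}, and use \eqref{eq:pointwise} elsewhere. The proposition follows. \qed

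\section{Equidistribution of Genus Orbits}\label{sec:final}
\begin{proof}[Proof of Theorem \ref{thm:weyl}]
If $N>|D|^{C_1}$, apply Proposition \ref{prop:large}. Otherwise write
\[
|\mu(F)|\le\E_{p\in\cP}|\mu(F)-\mu(F^{(p)})|+\E_{p\in\cP}\,\mu(|F^{(p)}|).
\]
Now apply Propositions \ref{prop:invariance} and \ref{prop:averages}, and recall that $P\geq\cL(D)^c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume $\|f\|_{\Lip}\le1$, and let $B\geq\max(R,2)$ be a parameter. Convolve $f$ on the right with a bump function of radius $1/B$ on $\bP^r(\R)$. This changes $f$ by $O(1/B)$, and makes its derivatives of order $j$ of size $O_j(B^j)$. Expand along the fibers:
\[
f(g,x)=\sum_{\mathbf b\in\bM_{r\times2}(\Q)}\hat f(g,\mathbf b)\,\psi(\tr x\mathbf b).
\]
Suppose that $g_f\in\G(\Zh)$ and $\|g_\infty\|\ll B$. Then only $\mathbf b$ with $R\mathbf b$ integral occur, and $\hat f(g,\mathbf b)\ll_C(B^2/\|\mathbf b\|)^C$ for every $C$. So the terms with $\|\mathbf b\|>B^3$ contribute $O(1/B)$.

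Let $\chi$ be the right convolution of the indicator of $\cF\cap\{\|g\|\le2B\}$ with a fixed bump function of small support and integral $1$. Then $\sum_{\gamma\in\G(\Z)}\chi(\gamma g)$ lies in $[0,1]$, and it equals $1$ at height at most $B$. The functions
\[
\phi_{\mathbf b}(g)=\chi(g_\infty)\mathbf 1_{\G(\Zh)}(g_f)\hat f(g,\mathbf b)
\]
are weights of complexity $O(B)$, and
\[
f(g,x)=\sum_{\|\mathbf b\|\le B^3}F_{\phi_{\mathbf b}}(g,x\mathbf b)+O\big(B^{-1}+\mathbf 1_{\hgt>B}\big).
\]
There are $B^{O(1)}$ non-zero terms in the sum. The error is controlled by \eqref{eq:cusp}. The term $\mathbf b=0$ is a function on $[\G]$, to which Theorem \ref{thm:duke} applies.

A term with $\mathbf b\ne0$ has Haar integral $0$. The homomorphism $(g,x)\mapsto(g,x\mathbf b)$ from $\bP^r$ to $\bP$ sends $\mu$ to the measure of a normalized homogeneous toral set of the same discriminant. Let $N_{\mathbf b}$ be the torsion order of this set. A non-zero column of $N_{\mathbf b}R\mathbf b$ is an integral relation for $\x$, so $M\le N_{\mathbf b}B^4$. Theorem \ref{thm:weyl} now gives
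\[
|\mu(f)-m(f)|\ll B^{-1}+B^{C}\varepsilon,\qquad\varepsilon=M^{-c}+\cL(D)^{-c},
\]
for some $C=C(r)$. Choose $B=\varepsilon^{-1/(C+1)}$ if this is at least $\max(R,2)$. Otherwise $R\varepsilon^{1/(C+1)}\gg1$, and the claim is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:genus}]
The variety $W^r$ is the quotient of $[\bP^r]$ by $\mathbf{SO}_2(\R)$ and a fixed compact open subgroup. By the main theorem of complex multiplication, the uniform measure on a genus orbit is the image of the measure $\mu$ of a normalized homogeneous toral set with the same $D$ and $M$; see \cite[\S2 and \S7.2]{Kha}. Apply Theorem \ref{thm:main} to the pull-back of $f$.
\end{proof}

\appendix
\section{Duke's Theorem with Level}\label{app:duke}
Theorem \ref{thm:duke} is known in substance, see \cite{Duk,CU} and \cite[\S4]{ELMV}. We recall the derivation because we need arbitrary orders, norm one tori, and polynomial dependence on the level.

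By smoothing and truncation it suffices to treat smooth compactly supported $f$, with a bound polynomial in $n$, in a Sobolev norm, and in the height of the support. The mass in the cusp is then controlled by applying this bound to a cut-off function. The non-constant forms in the spectral expansion of $f$ are restrictions of normalized automorphic forms $\varphi$ on $\mathbf{GL}_2$, of level $n^{O(1)}$, in cuspidal or unitary Eisenstein representations $\pi$. Let $\lambda\geq1$ bound the archimedean parameter and the weight of $\varphi$. It is enough to show that
\begin{equation}\label{eq:period}
\int_{[\T]}\varphi(tl)\dif t\ll(n\lambda)^{O(1)}|D|^{-c}.
\end{equation}

Let $\omega_\pi$ be the central character of $\pi$, and let $\eta$ be the quadratic character of $E$. Write $D=D_E\mathfrak f^2$ with $D_E$ fundamental. By Fourier expansion and the Hasse norm theorem, the left side of \eqref{eq:period} is the sum of the periods
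\[
\Pi_\xi=\int_{E^\times\A^\times\backslash\A_E^\times}\varphi(tl)\,\xi(\det t)\dif t,
\]
taken with respect to the probability measure. Here $\xi$ runs over the id\`ele class characters of $\Q$ with $\xi^2\omega_\pi=1$, modulo $\eta$. Only $\xi$ unramified outside $nD$ contribute, and there are $O_\epsilon((n|D|)^\epsilon)$ of them.

Waldspurger's formula \cite{Wal}, or Hecke's formula in the Eisenstein case, expresses $|\Pi_\xi|^2$ through central $L$-values and local integrals of matrix coefficients. Normalize the maximal compact subgroup of $E_p^\times/\Q_p^\times$ to have volume $1$, and let $p^j\,\|\,\mathfrak f$. Its elements that move the vertex $l_p$ of the Bruhat--Tits tree by at most $2i$ have measure $O(p^{i-j})$, for $i\le j$. The other elements of the torus move it by more than $2j$. By \cite{KS}, normalized matrix coefficients at distance $d$ are $\ll|n|_p^{-O(1)}(1+d)p^{-25d/64}$. So the local integral is $\ll|n|_p^{-O(1)}(1+j)^2p^{-25j/32}$, as in \cite{CU}. With the usual lower bounds for $L$-values at $1$, this gives
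\[
|\Pi_\xi|^2\ll_\epsilon(n\lambda)^{O(1)}|D|^\epsilon\,|D_E|^{-1/2}\,\mathfrak f^{-25/32}\,\big|L(\tfrac12,\pi\otimes\xi)L(\tfrac12,\pi\otimes\xi\eta)\big|.
\]

The representations $\pi\otimes\xi$ and $\pi\otimes\xi\eta$ are twists of representations with trivial central character and conductor $O(n^{O(1)})$ by quadratic characters. The conductors $d_1,d_2$ of these characters are prime to $2n$ and satisfy $d_1d_2\le|D|$. Each central value is $\ll_\epsilon(n\lambda)^{O(1)}d_i^{3/8+\epsilon}$, by Blomer and Harcos \cite[Theorem 2]{BH} in the cuspidal case and by Burgess \cite{Bur} in the Eisenstein case. Since $|D_E|^{-1/2}\mathfrak f^{-25/32}\le|D|^{-25/64}$, we obtain
\[
|\Pi_\xi|^2\ll_\epsilon(n\lambda)^{O(1)}|D|^{-1/64+\epsilon}.
\]
This proves \eqref{eq:period}.

\end{document}
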